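\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\begin{document}

\title{Random products in finite and profinite groups:\\ generation implies mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Three results are established. (1) In a finitely generated profinite group $G$, the product of $k$ random commutators converges in total variation to Haar measure on $G'$ if and only if $G$ is positively finitely generated.

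(2) In a positively finitely generated group, the analogous convergence holds for every word whose verbal subgroup has open closure, in particular for every non-commutator word.

(3) On an arbitrary finite group, the mixing time of a conjugation-invariant random walk, modulo the abelianization, is at most an absolute constant times the product of two generation times: that of the step distribution and that of the uniform distribution.

The first two are equidistribution forms of the width theorems of Nikolov and Segal. All three use the classification of finite simple groups.
\end{abstract}

\section{Introduction}

Nikolov and Segal showed that the commutator word has bounded width in $d$-generator finite groups \cite{NS1,NS2}, and that the same is true of every non-commutator word (see \cite{NS3}). Here we ask when a bounded product of word values is evenly distributed over the verbal subgroup.

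For a word $w$ and a profinite group $G$, let $\mu_w$ be the distribution of $w(x_1,\ldots,x_r)$, where the $x_i$ are independent Haar-random elements. We write $u_X$ for normalized Haar measure on a closed subgroup or coset $X$, and $\|\cdot\|$ for total variation distance. The group $G$ is \emph{positively finitely generated} (PFG) if, for some $k$, it is generated with positive probability by $k$ random elements \cite{M}. A finitely generated profinite group is PFG if it is prosoluble \cite{M}, or more generally if some finite group is not a quotient of any of its open subgroups \cite{BPS}.

\begin{theorem}\label{comm}
Let $G$ be a finitely generated profinite group and put $\kappa=\mu_{[x,y]}$.

\emph{(i)} If $G$ is PFG then $\|\kappa^{*k}-u_{G'}\|\to0$ as $k\to\infty$.

\emph{(ii)} If $G$ is not PFG then $\kappa^{*k}$ and $u_{G'}$ are mutually singular for every $k$.
\end{theorem}

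\begin{theorem}\label{words}
Let $G$ be a PFG group, and let $w\neq1$ be a word such that the closure $H$ of $w(G)$ is open. Then $\|\mu_w^{*k}-u_H\|\to0$ as $k\to\infty$.
\end{theorem}

By the solution of the restricted Burnside problem \cite{Z}, Theorem \ref{words} applies to $x^q$ and to every other non-commutator word.

Both theorems come from a principle that holds in all finite groups. For a probability measure $\mu$ on a finite group $G$, let $\nu(G,\mu)$ be the least $k\geq1$ such that $k$ independent samples from $\mu$ generate $G$ with probability at least $3/4$. Put $\nu(G)=\nu(G,u_G)$. A profinite group is PFG exactly when $\nu$ is bounded on its finite continuous quotients. For a $d$-generator finite group we always have $\nu(G)=O(d+\log\log|G|)$ \cite{L}.

\begin{theorem}\label{walk}
There is an absolute constant $C$ such that if $\mu$ is a conjugation-invariant probability measure on a finite group $G$, and $k=\nu(G,\mu)<\infty$, then
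\[
\|\mu^{*kt}-\mu^{*kt}*u_{G'}\|\leq2^{C\nu(G)-t/C}\qquad(t\in\mathbb{N}).
\]
\end{theorem}

Call a sequence of conjugacy classes a \emph{block} if independent random elements of these classes generate $G$ with probability at least $1/2$.

\begin{theorem}\label{classes}
There is an absolute constant $C$ with the following property. Let $C_1,\ldots,C_m$ be conjugacy classes of a finite group $G$, and let $X$ be the coset of $G'$ containing their product. If $t$ disjoint subsequences of $(C_1,\ldots,C_m)$ are blocks, then
\[
\|u_{C_1}*\cdots*u_{C_m}-u_X\|\leq2^{C\nu(G)-t/C}.
\]
\end{theorem}

For example, $O(\nu(G)^2)$ random commutators suffice to mix in any finite group; see (\ref{finitecomm}) below. We also obtain a counting form of the width theorems.

\begin{corollary}\label{count}
Let $w(x_1,\ldots,x_r)$ be either $[x_1,x_2]$ or a non-commutator word. Given $d$, $n\geq5$ and $\epsilon>0$, there exists $k$ such that the following holds in every $d$-generator finite group $G$ with no section $\Alt(n)$. For \emph{every} $g\in w(G)$, the equation $w(\mathbf{x}_1)\cdots w(\mathbf{x}_k)=g$ has at least $(1-\epsilon)|G|^{rk}/|w(G)|$ solutions.
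\end{corollary}

Equidistribution of word values was proved for finite simple groups by Garion and Shalev \cite{GS} and by Larsen, Shalev and Tiep \cite{LST}. Bounded densities on compact semisimple $p$-adic groups were obtained by Aizenbud and Avni \cite{AA} and by Glazer and Hendel \cite{GH}. Those groups have few irreducible characters of small degree, and this fails in our setting. Already in $C_p\wr C_{p^n}$, Frobenius's formula shows that the $L^2$-norm of the density of $\kappa^{*k}$ on the derived group tends to infinity with $n$, whatever $k$ is.

Our approach is to discard the tuples that do not generate $G$, and to bound from \emph{above} the fibres of the product map on those that remain. We do this by induction over quasi-minimal normal subgroups, a device taken from \cite{S} and \cite{NS1}, where it is used to find solutions. For an upper bound only the $G$-invariant characters of each such subgroup matter, and the errors are summable over the whole group.

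Section 2 lists the results that we quote, and Section 3 contains the elementary estimates. In Section 4 we derive Theorems \ref{comm}(i) and \ref{walk} from Theorem \ref{classes}, and prove Theorem \ref{comm}(ii). Theorem \ref{classes} is reduced in \S5 to two propositions, which are established in \S6 and \S7. Theorem \ref{words} and the corollary are proved in \S8.

\subsection*{Notation}

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$, also when $y$ is an automorphism. Groups are finite unless said to be profinite, and `simple' means non-abelian simple. Random elements are uniform and independent unless otherwise stated.

We have $\|\mu-\mu'\|=\sup_Y|\mu(Y)-\mu'(Y)|$. On a profinite group this equals the supremum of the distances in the finite continuous quotients.

The least degree of a faithful transitive permutation representation of $A$ is $l(A)$. The letter $c$ stands for absolute constants $\geq1$, not always the same. Logarithms are binary.

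\section{Simple groups and random generation: a r\'{e}sum\'{e}}

\subsection*{Simple groups}

Let $S$ be simple and let $T$ be quasisimple with $T/\mathrm{Z}(T)=S$. Let $b(S)$ be the least degree of a non-trivial irreducible character of the universal cover of $S$. For $y\in\Aut(S)$ put
\[
\beta(y)=\begin{cases}\log(n/f)/\log n&\text{if }S=\Alt(n),\ n\geq7,\\
\log|S:C_S(y)|/\log|S|&\text{otherwise.}\end{cases}
\]
Here $f$ is the number of fixed points of $y\in\Sym(n)$, replaced by $1$ if there are none.

\begin{description}
\item[(S1)] $\sum_{\chi\in\Irr(T)}\chi(1)^{-2}\leq c$ \cite{LS1}. Hence $\sum_{\chi(1)\leq x}\chi(1)^j\leq cx^{j+2}$ for $j\geq0$.

\item[(S2)] We have $|T|\leq|S|^2$ and $|\Out(S)|\leq c\log|S|$, and $b(S)\to\infty$ with $|S|$. If $S$ is of Lie type then $\log|S|\leq c(\log b(S))^2$. There is a subgroup $1<B<S$ whose conjugacy class is $\Aut(S)$-invariant, with $|S:B|\leq b(S)^c$.

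These facts follow from the tables in \cite[Chapter 5]{KL}, which include the Landazuri--Seitz bounds. In large degree or dimension, take for $B$ the stabilizer of a point, a singular point, or an incident point--hyperplane pair. Otherwise take a Sylow subgroup.

\item[(S3)] Let $S$ be of Lie type. Then
\[
|\chi(g)|\leq\chi(1)^{1-\log|g^T|/(c\log|T|)}\qquad(\chi\in\Irr(T),\ g\in T)
\]
by Larsen and Tiep \cite{LT}. Also $\sum|D|^{-1}\leq c$, the sum being over the conjugacy classes $D$ of $S$ \cite{LS2}. So at most $cx^2$ elements of $S$ lie in classes of size at most $x$.

\item[(S4)] For large $n$, $\chi\in\Irr(\Sym(n))$ and $y\in\Sym(n)$, we have $|\chi(y)|\leq\chi(1)^{1-\beta(y)/c}$ \cite{MS}.

\item[(S5)] For each word $v\neq1$ there is $\delta>0$ such that, for all large $S$, the word $v$ takes any given value in $\Aut(S)$ with probability at most $|S|^{-\delta}$ \cite{LaS}.

\item[(S6)] If $\log|S|/\log l(S)$ is large enough, then $S$ has a non-trivial $\Aut(S)$-invariant irreducible character of degree at most $l(S)^c$.

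Indeed, $S$ is then alternating or classical, of large degree or dimension. For alternating and linear groups, use the doubly transitive action on points; points and hyperplanes afford the same character. For the others, use an eigenspace of the collinearity graph in the rank $3$ action on singular points.
\end{description}

\subsection*{Random generation}

Changing the threshold $3/4$ alters $\nu(G)$ by only a bounded factor.

\begin{description}
\item[(G1)] $G$ has at most $n^{\nu(G)+c}$ maximal subgroups of index $n$ \cite{L}.

\item[(G2)] Up to absolute constant factors, $\nu(G)$ equals
\[
d(G)+\max_A\frac{\log\mathrm{rk}_A(G)}{\log l(A)}
\]
\cite{JP}. Here $d(G)$ is the least number of generators of $G\neq1$, $A$ runs over the non-abelian chief factors, and $\mathrm{rk}_A(G)$ is the largest $r$ such that some normal section of $G$ is a direct product of $r$ chief factors isomorphic to $A$.

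\item[(G3)] Let $L$ have a unique minimal normal subgroup $A$, with $A$ non-abelian. Let $L_m\leq L^m$ consist of the tuples whose entries agree modulo $A$. A finitely generated profinite group is PFG if and only if there exists $K$ such that $m\leq l(A)^K$ for each of its continuous quotients of the form $L_m$. Open subgroups of PFG groups are PFG. Both statements are from \cite{JP}.

\item[(G4)] Let $G_0$ be the intersection of the centralizers of the simple chief factors of $G$. Then $G/G_0$ is semisimple-by-soluble, and its non-abelian chief factors are simple. Suppose that $G=G'\langle Y\rangle=G_0\langle Y\rangle$, and put $\epsilon=1/(c|Y|)$. For each non-central abelian chief factor $A$, some $y\in Y$ satisfies $|[A,y]|\geq|A|^{\epsilon}$. For each chief factor $S^n$ with $n\geq2$, some $y\in Y$ moves at least $\epsilon n$ of the simple factors \cite[\S2.1]{NS3}.
\end{description}

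Say that $G$ is \emph{$a$-bounded}, where $a\geq1$, if $d(G)\leq a$ and, for each $n$, $G$ has at most $n^a$ maximal subgroups of index $n$ and at most $n^a$ $G$-isomorphism classes of abelian chief factors of order $n$.

\begin{lemma}\label{abounded}
Every finite group $G$ is $c\nu(G)$-bounded.
\end{lemma}

\begin{proof}
By (G1), only the last condition needs proof (cf.\ \cite{KV}). Put $R=(\mathbb{Z}/|G|\mathbb{Z})[G]$ and $G^*=R\rtimes G$. Then $d(G^*)\leq d(G)+1$ and $\mathrm{rk}_A(G^*)=\mathrm{rk}_A(G)$, so $\nu(G^*)\leq c\nu(G)$ by (G2). An abelian chief factor of $G$ of order $n$ is isomorphic to $R/I$ for some maximal submodule $I$, and $I\rtimes G$ is maximal of index $n$ in $G^*$. Now apply (G1) to $G^*$.
\end{proof}

\begin{lemma}\label{nonab}
A chief series of an $a$-bounded group $G$ has at most $v^{ca}$ non-abelian factors $S^n$ with $b(S)^n=v$.
\end{lemma}

\begin{proof}
Let $A=S^n$ be such a factor, put $L=G/C_G(A)$, and take $B$ as in (S2). By the Frattini argument, $N_L(B^n)$ is a proper supplement to $A$, of index at most $v^c$. A maximal subgroup containing it is core-free in $L$. Different non-abelian factors of a chief series have different centralizers, so we obtain different maximal subgroups of $G$.
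\end{proof}

\section{Averaging lemmas}

Let $\theta\in\Irr(N)$ be afforded by a unitary representation $\rho$, and let $y$ act on $N$ as an automorphism. If $y$ fixes $\theta$, there is a unitary operator $T_y$, unique up to a scalar, with $\rho(x^y)=T_y^{-1}\rho(x)T_y$. We put
\[
r_\theta(y)=|\tr T_y|/\theta(1)\leq1.
\]
If $y$ does not fix $\theta$, put $r_\theta(y)=0$. When $N\lhd G$ and $\theta$ is $G$-invariant, $r_\theta$ is a class function on $G$ and $r_\theta(y^{-1})=r_\theta(y)$.

\begin{lemma}\label{schur}
The operator $\E_{x\in N}\,\rho([x,y])$ is $r_\theta(y)$ times a unitary operator, and
\[
r_\theta(y)^2=\E_{x\in N}\,\theta([x,y])/\theta(1).
\]
\end{lemma}

\begin{proof}
By Schur's lemma the average of $\rho(x)^{-1}\rho(x^y)$ is $0$ if $y$ moves $\theta$, and is $\theta(1)^{-1}\tr(T_y^{-1})\,T_y$ otherwise.
\end{proof}

\medskip

Fix conjugacy classes $C_1,\ldots,C_m$ of $G$. For $N\lhd G$ define
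\[
\varepsilon(N)=\sum_{\theta}\theta(1)^2\prod_{i=1}^mr_\theta(C_i),
\]
where $\theta$ runs over the non-trivial \emph{$G$-invariant} irreducible characters of $N$.

\begin{lemma}\label{fibre}
Suppose that $y_1,\ldots,y_m$ generate $G$, where $y_i\in C_i$. Then for random $x_i\in N$ and every $z\in G$,
\[
\Prob(y_1^{x_1}\cdots y_m^{x_m}=z)\leq(1+\varepsilon(N))/|N|.
\]
\end{lemma}

\begin{proof}
Put $p_i=y_1\cdots y_i$ and $z_i=p_{i-1}y_i^{-1}p_{i-1}^{-1}$. The $z_i$ generate $G$. Since $y^x=[x,y^{-1}]y$, we have
\[
y_1^{x_1}\cdots y_m^{x_m}=\xi p_m,\qquad\xi=[x_1',z_1]\cdots[x_m',z_m],
\]
where the elements $x_i'=p_{i-1}x_ip_{i-1}^{-1}$ are again random in $N$. Fourier inversion on $N$ gives
\[
\Prob(\xi=x)=\frac1{|N|}\sum_{\theta\in\Irr(N)}\theta(1)\tr\Big(\rho_\theta(x)^{-1}\prod_i\E\,\rho_\theta([x_i',z_i])\Big).
\]
By Lemma \ref{schur}, the term for $\theta$ vanishes unless every $z_i$ fixes $\theta$. In that case $\theta$ is $G$-invariant, and the term has modulus at most $\theta(1)^2\prod_i r_\theta(C_i)$.
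\end{proof}

\medskip

For random $y_i\in C_i$ put
\[
\Phi(G)=|G'|\,\max_z\,\Prob\big(\langle y_1,\ldots,y_m\rangle=G\text{ and }y_1\cdots y_m=z\big).
\]
For a quotient of $G$, both $\Phi$ and $\varepsilon$ are defined using the images of the $C_i$.

\begin{lemma}\label{step}
\emph{(i)} If $N\lhd G$ and $N\leq G'$ then $\Phi(G)\leq(1+\varepsilon(N))\,\Phi(G/N)$.

\emph{(ii)} If $G$ is nilpotent then $\Phi(G)\leq1$.
\end{lemma}

\begin{proof}
(i) Partition $C_1\times\cdots\times C_m$ into orbits under conjugation by $N^m$. Consider an orbit that contains a generating tuple with product $z$. Every member of this orbit generates $G$ modulo $N$ and has product in $zN$. By Lemma \ref{fibre}, the proportion of its members with product $z$ is at most $(1+\varepsilon(N))/|N|$. Sum over these orbits.

(ii) This is clear if $G$ is abelian. Otherwise let $Z=\gamma_s(G)$ be the last non-trivial term of the lower central series, and put $K=\gamma_{s-1}(G)$. For $x_i\in K$ we have
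\[
\prod y_i^{x_i}=\prod y_i\cdot\prod[y_i,x_i].
\]
If the $y_i$ generate $G$, the last factor defines a homomorphism of $K^m$ onto $Z$. The argument of (i), applied to $K^m$-orbits, gives $\Phi(G)\leq\Phi(G/Z)$. Now use induction.
\end{proof}

\section{Deduction of Theorems \ref{comm} and \ref{walk}}

Assume Theorem \ref{classes} for the present. Take $kt$ samples from $\mu$, where $k=\nu(G,\mu)$, and divide them into $t$ runs of length $k$. Given their conjugacy classes, the samples are independent and uniform in those classes.

By Markov's inequality, the classes of a run form a block with probability at least $1/2$. By Hoeffding's inequality there are at least $t/4$ blocks, except with probability at most $\exp(-t/8)$. The average of the measures $u_X$ is $\mu^{*kt}*u_{G'}$. So Theorem \ref{walk} follows from Theorem \ref{classes}, with a larger constant.

Given that $x$ lies in a class $D$, the commutator $[x,y]=x^{-1}x^y$ has distribution $u_{D^{-1}}*u_D$. Apply the same argument to the classes of $x_1,\ldots,x_{kt}$, where now $k=\nu(G)$. This gives
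\begin{equation}\label{finitecomm}
\|\kappa^{*\nu(G)t}-u_{G'}\|\leq2^{c\nu(G)-t/c}
\end{equation}
for every finite group $G$. The distance does not increase under further convolution, so Theorem \ref{comm}(i) follows.

\medskip

We turn to Theorem \ref{comm}(ii).

\begin{lemma}\label{singular}
Let $L$ and $A$ be as in \emph{(G3)}, and let $\theta\in\Irr(A)$ be $L$-invariant of degree $e>1$. Then in the group $L_m$ we have $\|\kappa^{*k}-u_{L_m'}\|\geq1-8e^{4k}/m$.
\end{lemma}

\begin{proof}
Extend $\rho=\rho_\theta$ to a unitary projective representation $T$ of $L$ such that $T(xg)=\rho(x)T(g)$ for $x\in A$, with factor set depending only on cosets of $A$ \cite[Chapter 11]{I}. For unitary $U,V$ and random $x,x'\in A$, two applications of the orthogonality relations give
\[
\E\,[\rho(x)U,\rho(x')V]=e^{-1}\,\E\;\overline{\tr(\rho(x')V)}\,\rho(x')V=e^{-2}\cdot1.
\]

Let $(z_1,\ldots,z_m)$ be a product of $k$ random commutators in $L_m$, and condition on the images of the $2k$ variables in $L/A$. The $z_j$ are then independent and identically distributed, and $|\E\tr T(z_j)|=e^{1-2k}$.

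If instead $(z_1,\ldots,z_m)$ is random in a coset of $A^m\leq L_m'$, then the $z_j$ are independent and $\E\tr T(z_j)=0$.

Since $|\tr T(z_j)|\leq e$, Chebyshev's inequality shows that the event
\[
\Big|\frac1m\sum_j\tr T(z_j)\Big|>\frac12e^{1-2k}
\]
has probability at least $1-4e^{4k}/m$ in the first case, and at most $4e^{4k}/m$ in the second.
\end{proof}

\medskip

Suppose that $G$ is a $d$-generator profinite group that is not PFG. By (G3), for every $K$ it has a quotient $L_m$ with $m>l(A)^K$, where $A=S^n$.

We have $l(A)\geq l(S)^{n/2}$. For in a core-free subgroup of $S^n$, each coordinate with proper projection contributes at least $l(S)$ to the index, while the other coordinates are linked in diagonals of length at least $2$.

We also have $m\leq|A|^d$, because the $m$ projections of a generating $d$-tuple are distinct and agree modulo $A$. Hence $|S|>l(S)^{K/(2d)}$.

For large $K$, the $n$th tensor power of the character in (S6) is therefore an $L$-invariant character of $A$ of degree $e\leq l(A)^c$. Letting $K\to\infty$ in Lemma \ref{singular}, we get $\|\kappa^{*k}-u_{G'}\|=1$. This is Theorem \ref{comm}(ii).

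\section{Products of classes: reductions}

In this section and the next two we keep the hypotheses of Theorem \ref{classes}. By Lemma \ref{abounded}, $G$ is $a$-bounded with $a=c\nu(G)$.

Following \cite{NS1}, call $N\lhd G$ \emph{quasi-minimal} if it is minimal subject to $N=[N,G]\neq1$. Let $Z$ be the intersection of such an $N$ with the hypercentre of $G$. Then $Z<N$, and by minimality $Z$ contains every normal subgroup of $G$ that is properly contained in $N$. So $N/Z$ is a chief factor. As $N$ lies in every term of the lower central series, it centralizes $Z$.

If $N/Z\cong S^n$ is non-abelian then $N'\not\leq Z$, so $N$ is perfect. It is then a central product of $n$ quasisimple groups, which $G$ permutes transitively.

Choose normal subgroups $1=K_0<K_1<\cdots<K_s$ such that $G/K_s$ is nilpotent and each $N_j=K_j/K_{j-1}$ is quasi-minimal in $G/K_{j-1}$. Let $N_j/Z_j$ be the associated chief factor, and put $\varepsilon_j=\varepsilon(N_j)$. By Lemma \ref{step},
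\[
\Phi(G)\leq\prod_j(1+\varepsilon_j).
\]

\begin{proposition}\label{sol}
The sum of the $\varepsilon_j$ with $N_j$ soluble is at most $\sum_{v\geq2}v^{3a+4-t/2}$.
\end{proposition}

\begin{proposition}\label{insol}
There is an absolute constant $\sigma>0$ such that, if $\sigma t\geq8$, the sum of the remaining $\varepsilon_j$ is at most $c\sum_{v\geq2}v^{ca+4-\sigma t/2}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{classes}]
We may suppose that $t$ exceeds a large constant multiple of $a$, since otherwise the assertion is empty for large $C$. As $\sum_{v\geq2}v^{-h}\leq2^{2-h}$ for $h\geq2$, the two propositions give $\Phi(G)\leq1+2^{ca-t/c}$.

Random elements $y_i\in C_i$ fail to generate $G$ with probability at most $2^{-t}$. So for every $Y\subseteq X$,
\[
\Prob(y_1\cdots y_m\in Y)\leq2^{-t}+\Phi(G)u_X(Y)\leq u_X(Y)+2^{-t}+2^{ca-t/c}.
\]
The theorem follows.
\end{proof}

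\section{The soluble case}

Here we prove Proposition \ref{sol}. Fix $j$ with $N=N_j$ soluble, and write $Z=Z_j$ and $V=N/Z$. Then $V$ is a simple $\mathbb{F}_pG$-module, of dimension $n$ say. We identify $V^*$ with $\Hom(V,\mathbb{C}^*)$.

\begin{lemma}
$\varepsilon_j\leq|V|^{a+1-t/2}$.
\end{lemma}

\begin{proof}
Let $\theta\neq1$ be a $G$-invariant irreducible character of $N$. It is not linear, because $N=[N,G]$. So its centre is a proper $G$-invariant subgroup of $N$ containing $Z$, and hence equals $Z$. As $N/Z$ is abelian, $\theta$ vanishes off $Z$ and $\theta(1)^2=|V|$ \cite[2.30, 2.31]{I}. In particular, $\theta$ is determined by its central character $\lambda\in\Hom(Z/[Z,G],\mathbb{C}^*)$.

By Lemma \ref{schur},
\[
r_\theta(y)^2\leq\Prob([x,y]\in Z)=|[V,y]|^{-1}.
\]
A block has representatives $y_i$ that generate $G$, and for these $V=\sum[V,y_i]$. Thus each block contributes a factor at most $|V|^{-1/2}$ to $\prod r_\theta(C_i)$.

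It remains to show that $|Z/[Z,G]|\leq|V|^a$. Send each character $\lambda$ of this group to the $G$-invariant pairing $\lambda([\cdot,\cdot])$ on $V$. This is a homomorphism into $\Hom_G(V,V^*)$, which has order at most $|V|$. Its kernel has order $|M|/|V|$, where $M=N/N'[Z,G]$.

Let $g_1,\ldots,g_d$ generate $G$, with $d\leq a$. Then $M=[M,G]=\prod[M,g_i]$, and each $[M,g_i]$ is an image of $V$. So $|M|\leq|V|^a$, as required.
\end{proof}

\medskip

The module $V$ may occur arbitrarily often in a chief series. The next lemma shows that few of its occurrences contribute any error.

\begin{lemma}
There are at most $|V|^{a+3}$ indices $j$ with $\varepsilon_j\neq0$ and $N_j/Z_j\cong V$.
\end{lemma}

\begin{proof}
Put $E=C_G(V)$. For each such $j$, identify $N_j/Z_j$ with $V$ and choose a non-trivial invariant character of $N_j$, with central character $\lambda_j$. Define
\[
f_j:E\to V^*,\qquad f_j(g)(xZ_j)=\lambda_j([x,g])\quad(x\in N_j).
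\]
Since $\lambda_j$ is $G$-invariant, $f_j$ is a well-defined $G$-homomorphism. It vanishes on $K_{j-1}$. It does not vanish on $K_j$, because the chosen character is not linear. Hence the $f_j$ are linearly independent over $\mathbb{F}_p$.

Now use the exact sequence
\[
H^1(G,V^*)\to\Hom_G(E,V^*)\to H^2(G/E,V^*).
\]
The first term has dimension at most $an$. The last embeds in $H^2(P,V^*)$, where $P$ is a Sylow $p$-subgroup of $G/E\leq\mathrm{GL}_n(p)$. As $|P|\leq p^{n(n-1)/2}$, a power-commutator presentation of $P$ has at most $n^4$ relations. So the middle term has dimension at most $an+n^5\leq|V|^{a+3}$.
\end{proof}

\medskip

There are at most $v^a$ possible modules $V$ of order $v$. Proposition \ref{sol} now follows from the two lemmas.

\section{The quasisimple case}

We first extend (S3) and (S4) to arbitrary automorphisms and covering groups.

\begin{lemma}\label{twist}
There is an absolute constant $\sigma\in(0,1]$ such that $r_\theta(y)\leq\theta(1)^{-\sigma\beta(y)}$ whenever $T$ is quasisimple, $\theta\in\Irr(T)$ and $y\in\Aut(T)$.
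\end{lemma}

\begin{proof}
We may assume that $\theta\neq1$, that $y$ fixes $\theta$, and that $y$ acts non-trivially on $S=T/\mathrm{Z}(T)$. Then $T_y$ is not a scalar, so $r_\theta(y)<1$. We may therefore assume that $S$ is large. Write $\beta=\beta(y)$.

\medskip

\textbf{Case 1.} \emph{$S$ is of Lie type.} Put $s=|S:C_S(y)|=|S|^\beta$, so that $s\geq b(S)$. For random $x\in T$, the image of $[x,y]$ in $S$ is uniform on a set of size $s$. By (S3), at most $cs^{1/2}$ members of this set lie in classes of size at most $s^{1/4}$. At the others, (S3) gives
\[
|\theta([x,y])|/\theta(1)\leq u:=\theta(1)^{-\beta/c_1}
\]
for an absolute constant $c_1\geq4$. As $\theta(1)\leq|S|$, we have $s^{-1/4}\leq u$. So by Lemma \ref{schur},
\[
r_\theta(y)^2\leq u+cs^{-1/2}\leq u(1+cs^{-1/4}).
\]
By (S2), the quantity $\log(1/u)\geq(\log b(S))^2/(c_1\log|S|)$ is bounded away from $0$. Hence $r_\theta(y)^2\leq u^{1/2}$ for large $S$.

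\medskip

\textbf{Case 2.} \emph{$S=\Alt(n)$.} If $\theta$ is the restriction of a character of $\Sym(n)$, use (S4). Otherwise $\theta$ is a spin character or belongs to a self-conjugate partition. Its degree then grows faster than any power of $n$, so we may assume that $\theta(1)\geq n^4$.

Let $L=\langle S,y\rangle\leq\Sym(n)$. Conjugation by the operators $T_h$ affords the character $\psi(h)=|\tr T_h|^2$ of $L$, and $r_\theta(y)^2=\psi(y)/\psi(1)$. Let $\Psi$ be the character of $\Sym(n)$ induced from $\psi$. If $y$ has two fixed points, it commutes with a transposition, and $r_\theta(y)^2=\Psi(y)/\Psi(1)$. If not, then $\beta=1$ and $r_\theta(y)^2\leq2\Psi(y)/\Psi(1)$.

Each $\chi\in\Irr(S)$ occurs in $\psi|_S=\theta\overline{\theta}$ with multiplicity $\langle\theta,\theta\chi\rangle\leq\chi(1)$. So by (S1), the constituents of $\Psi$ of degree at most $\theta(1)^{1/4}$ make up a fraction at most $c/\theta(1)$ of $\Psi(1)$. Apply (S4) to the other constituents. With $u=\theta(1)^{-\beta/c_2}$, for an absolute constant $c_2\geq4$, we obtain
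\[
\Psi(y)/\Psi(1)\leq u+c/\theta(1)\leq u(1+cn^{-3}).
\]
Since $\beta\geq1/(n\log n)$, we have $\log(1/u)\geq1/(c_2n)$. Also $u\to0$ when $\beta=1$. In both cases $r_\theta(y)^2\leq u^{1/2}$ for large $n$.
\end{proof}

\begin{lemma}\label{block}
Let $N=N_j$ be insoluble and let $\theta\in\Irr(N)$ be $G$-invariant. Then the product of the $r_\theta(C_i)$ over any block is at most $\theta(1)^{-\sigma/2}$.
\end{lemma}

\begin{proof}
Write $N/Z=S^n$, and choose representatives $y_i$ of the classes in the block that generate $G$.

Suppose that $n\geq2$. Then $\rho_\theta$ is a tensor product of $n$ representations of equal degree $e$. We may choose $T_y$ to permute the tensor factors by unitary maps. Its trace is then a product of traces of unitary $e\times e$ matrices, one for each of the $\mathrm{cyc}(y)$ cycles of $y$ on the factors. Thus $r_\theta(y)\leq e^{\mathrm{cyc}(y)-n}$. Transitivity gives
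\[
\sum(n-\mathrm{cyc}(y_i))\geq n-1\geq n/2,
\]
so the product is at most $\theta(1)^{-1/2}$.

Suppose that $n=1$. By Lemma \ref{twist} it is enough to show that $\sum\beta(y_i)\geq1/2$. We have $\bigcap C_S(y_i)=1$, and this gives $\sum\beta(y_i)\geq1$ unless $S=\Alt(h)$ with $h\geq7$.

In that case let $y_i$ have $f_i$ fixed points. We may assume that each $f_i\geq1$. Random conjugates of the $y_i$ have on average $\Lambda=h\prod(f_i/h)$ common fixed points. The events that two given points are fixed by all of them are non-positively correlated, so the variance is at most $\Lambda$. By the definition of a block, there is no common fixed point with probability at least $1/2$. Chebyshev's inequality now gives $\Lambda\leq2$, whence $\sum\beta(y_i)\geq\log(h/2)/\log h\geq1/2$.
\end{proof}

\medskip

\begin{proof}[Proof of Proposition \ref{insol}]
Let $N_j/Z_j=S^n$. An invariant character of $N_j$ is determined by its constituent $\phi$ on one quasisimple factor, and has degree $\phi(1)^n$. By Lemma \ref{block} and (S1),
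\[
\varepsilon_j\leq\sum_{\phi\neq1}\phi(1)^{n(2-\sigma t/2)}\leq c\,b(S)^{n(4-\sigma t/2)}.
\]
Sum over $j$, using Lemma \ref{nonab}.
\end{proof}

\medskip

This completes the proofs of Theorems \ref{comm}, \ref{walk} and \ref{classes}.

\section{Generation by word values}

Let $G$, $w$ and $H$ be as in Theorem \ref{words}, and put $\mu=\mu_w$. By (G3), $\nu$ is bounded on the finite continuous quotients of $H$, so they are all $a$-bounded for one value of $a$. In view of Theorem \ref{walk}, Theorem \ref{words} is a consequence of the next two propositions.

\begin{proposition}\label{abel}
The image of $\mu^{*k}$ in $H/H'$ tends to Haar measure in total variation.
\end{proposition}

\begin{proposition}\label{gen}
The numbers $\nu(\overline{H},\mu)$ are bounded as $\overline{H}$ runs over the finite continuous quotients of $H$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{abel}]
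We may assume that $H$ is abelian. Put $Q=G/H$ and $q=|Q|$. For $\mathbf{x}\in G^r$ and $\mathbf{h}\in H^r$ we have
\[
w(\mathbf{hx})=D_{\mathbf{x}}(\mathbf{h})\,w(\mathbf{x}),
\]
where $D_{\mathbf{x}}:H^r\to H$ is a continuous homomorphism depending only on the image of $\mathbf{x}$ in $Q^r$. Let $B$ be the product of the images of these finitely many maps.

Corestriction of the identity map gives a crossed homomorphism $\Delta:G\to H$ with $\Delta(h)=h^q$ for $h\in H$. Apply the associated homomorphism $G\to H\rtimes Q$ to $w(\mathbf{x})$. This yields
\[
w(\mathbf{x})^q=D_{\mathbf{x}}(\Delta(x_1),\ldots,\Delta(x_r))\in B.
\]
So the finitely generated abelian profinite group $H/B$ has finite exponent, and is finite.

With probability tending to $1$, every element of $Q^r$ occurs among the images of $k$ random tuples. Conditionally on such a list of images, the distribution of the product of the $k$ word values is $B$-invariant. Finally, the induced walk on $H/B$ tends to the uniform measure, since its support generates $H/B$ and contains $1$.
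\end{proof}

\subsection*{Fixed points}

Call $y$ \emph{$\epsilon$-mobile} on a non-central chief factor $A$ if one of the following holds:
\begin{itemize}
\item $A$ is abelian and $|[A,y]|\geq|A|^\epsilon$;
\item $A$ is simple and $\beta(y)\geq\epsilon$;
\item $A=S^n$ with $n\geq2$, and $y$ moves at least $\epsilon n$ of the factors.
\end{itemize}
A sequence is \emph{$\epsilon$-mobile} if, for every non-central chief factor, some term is $\epsilon$-mobile on that factor. These properties depend only on conjugacy classes.

\begin{lemma}\label{fpr}
For each $\epsilon>0$ there is $\eta>0$ with the following property. If $L$ is a primitive group of degree $D$, and $y\in L$ is $\epsilon$-mobile on a minimal normal subgroup $A$, then the proportion of points fixed by $y$ is at most $D^{-\eta}$.
\end{lemma}

\begin{proof}
We may assume that $y$ lies in a point stabilizer $M$. Put $B=A\cap M$. As $A$ is transitive, $D=|A:B|$, and the proportion in question is
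\[
\pi=\Prob_{x\in A}([x,y]\in B).
\]
If $A$ is abelian then $B=1$ and $\pi\leq D^{-\epsilon}$.

\medskip

\textbf{Case 1.} \emph{$A$ is simple.} Let $m_\theta\leq\theta(1)$ be the multiplicity of $\theta\in\Irr(A)$ in the permutation character, so that $\sum m_\theta\theta(1)=D$. Expanding the indicator function of $B$ and using Lemma \ref{schur}, we get
\[
\pi\leq D^{-1}\sum_\theta m_\theta\,\theta(1)\,r_\theta(y).
\]
Split the sum at $\theta(1)=D^{1/8}$. Then (S1) and Lemma \ref{twist} give $\pi\leq cD^{-1/2}+D^{-\sigma\epsilon/8}$. For bounded $D$ use $\pi\leq1-1/D$.

\medskip

Now let $A=S^n$ with $n\geq2$. The group $M$ is transitive on the factors. The $j$th coordinate of $[x,y]$ is $v_j=x_j^{-1}x_{j'}^{\alpha_j}$, where $j'=jy^{-1}$ and $\alpha_j\in\Aut(S)$.

\medskip

\textbf{Case 2.} \emph{The projections $B_j$ of $B$ are proper subgroups.} Since $M$ is maximal and normalizes $\prod B_j$, we have $B=\prod B_j$. So $D=|S:B_1|^n$. Omit one index from each cycle of $y$. The remaining $v_j$ are independent and uniform, and there are at least $\epsilon n/2$ of them. Hence $\pi\leq D^{-\epsilon/2}$.

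\medskip

\textbf{Case 3.} \emph{$B$ is subdirect.} Then $B$ is a product of diagonal subgroups, each of length at least $2$. So $[x,y]\in B$ implies equations $v_j=v_{j^*}^{\phi_j}$, where $j\mapsto j^*$ is a permutation without fixed points and $\phi_j\in\Aut(S)$.

Keep only the equations with $j'\neq j$. Each shares a variable with at most $12$ others, so some $\epsilon n/13$ of them are independent. As $D\leq|S|^n$, it suffices to show that each holds with probability at most $|S|^{-1/c}$.

Unless $j^*=j'$ and $j''=j$, one of $x_j$, $x_{j'}$ occurs only once in the equation, and the probability is $1/|S|$. In the exceptional case, fix $x_{j'}$. The equation becomes $vv^\gamma=g$, where $v=v_j$ is uniform, $\gamma\in\Aut(S)$ and $g\in S$. By the orthogonality relations, $\E\,\rho_\chi(v)\rho_\chi(v^\gamma)$ is either $0$ or $\chi(1)^{-1}$ times a unitary operator. So the probability is at most $|S|^{-1}\sum_\chi\chi(1)$. This is less than $1$, and it is at most $c|S|^{-1/4}$ by (S1), on splitting the sum at $\chi(1)=|S|^{1/4}$.
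\end{proof}

\begin{lemma}\label{conjgen}
Given $a$ and $\epsilon$ there exists $s$ with the following property. Suppose that a sequence in an $a$-bounded group $L$ generates $L/L'$ and has $s$ disjoint $\epsilon$-mobile subsequences. Then random conjugates of its terms generate $L$ with probability at least $7/8$.
\end{lemma}

\begin{proof}
The conjugates lie in no normal maximal subgroup. By Lemma \ref{fpr}, they all lie in any other given maximal subgroup, of index $D$, with probability at most $D^{-\eta s}$. Choose $s$ so that $\sum_{D\geq2}D^{a-\eta s}\leq1/8$.
\end{proof}

\subsection*{Word values}

Chief factors of $H$ are those of its finite continuous quotients, taken up to $H$-isomorphism.

\begin{lemma}\label{large}
There exist $\epsilon_0>0$ and $k$ such that, with probability at least $1/2$, a sequence of $k$ samples from $\mu$ generates $H/H'$ and contains, for every simple chief factor of $H$, a term that is $\epsilon_0$-mobile on it.
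\end{lemma}

\begin{proof}
By Proposition \ref{abel}, the products of long disjoint runs of samples are nearly uniform in the PFG group $H/H'$. So the first condition holds with probability tending to $1$.

A simple chief factor $S$ of $H$ is a direct factor of a chief factor $S^n$ of $G$. Write the action of $x_i$ on $S^n$ as $(x_{i1},\ldots,x_{in})\pi_i\in\Aut(S)\wr\Sym(n)$, and condition on its coset modulo $S^n$. The $x_{ij}$ are then independent, and uniform in cosets of $S$. The automorphism $y$ induced on $S$ by $w(\mathbf{x})$ is a word $v$ in the $x_{ij}$, obtained by adding second subscripts to the letters of $w$. So $v$ is reduced, and has the same length $\ell$ as $w$. Up to renaming the variables there are only finitely many such $v$. The probability of any event is at most $|\Out(S)|^\ell$ times its probability when the variables are uniform in $\Aut(S)$.

Suppose that $S$ is large and of Lie type. Take $\delta\leq1$ as in (S5) for all these words $v$. If two elements of one coset of $S$ have $S$-classes of size at most $x$, then their quotient has a class of size at most $x^2$. So by (S3), at most $c|\Out(S)||S|^{\delta/2}$ automorphisms have $\beta\leq\delta/8$. Hence
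\[
\Prob(\beta(y)\leq\delta/8)\leq c|\Out(S)|^{\ell+1}|S|^{-\delta/2}\leq b(S)^{-\delta/4}.
\]

Suppose that $S=\Alt(h)$ with $h$ large. Follow a point through the letters of $v$, evaluated at uniform permutations. Until the path meets itself, each step uses a value not yet revealed. So the point is fixed with probability at most $\ell^2/(h-\ell)$. By Markov's inequality, $\Prob(\beta(y)\leq1/2)=O_\ell(h^{-1/2})$, which is again at most $b(S)^{-\delta/4}$.

By Lemma \ref{nonab}, the probability that all $k$ samples fail on some large $S$ is at most $\sum_{b\geq2}b^{ca-\delta k/4}$. This tends to $0$. Only finitely many simple chief factors remain. On each of them a sample acts non-trivially with positive probability, because the $w$-values generate $H$ topologically. So any small enough $\epsilon_0$ and large enough $k$ will do.
\end{proof}

\medskip

\begin{proof}[Proof of Proposition \ref{gen}]
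Let $L$ be a finite continuous quotient of $H$. Call a sequence of length $k$ in $L$ \emph{good} if it has the two properties of Lemma \ref{large}, with $L$ in place of $H$. Goodness depends only on conjugacy classes. The constants $\epsilon_i$ and $s_i$ below are independent of $L$.

The abelian chief factors of $L/L_0$ are chief factors of its largest soluble quotient. Applying (G4) to that quotient, we see that a good sequence is $\epsilon_1$-mobile in $L/L_0$. By Lemma \ref{conjgen}, the terms of any $s_1$ good sequences have conjugates that generate $L/L_0$. These conjugates also generate $L/L'$.

Now apply (G4) to $L$ itself. It shows that any $s_1$ good sequences together form an $\epsilon_2$-mobile sequence in $L$. By Lemma \ref{conjgen} again, random conjugates of the terms of $s_1s_2$ good sequences generate $L$ with probability at least $7/8$.

By Lemma \ref{large}, a bounded number of samples from $\mu$ include $s_1s_2$ disjoint good sequences with probability at least $7/8$. Given their classes, the samples are independent and uniform in those classes. So they generate $L$ with probability at least $3/4$.
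\end{proof}

\medskip

\begin{proof}[Proof of Corollary \ref{count}]
The groups in question are the finite continuous quotients of a single $d$-generator profinite group, which is PFG by \cite{BPS}. By Theorems \ref{comm} and \ref{words}, there exists $h$ such that $\|\mu_w^{*h}-u\|\leq\epsilon/2$ in all of them, where $u=u_{w(G)}$.

Write $\min(\mu_w^{*h},u)=(1-f)u$. Then $0\leq f\leq1$, and $f$ has mean at most $\epsilon/2$. For every $g\in w(G)$,
\[
|w(G)|\,\mu_w^{*2h}(g)\geq\E_{x\in w(G)}(1-f(x))(1-f(x^{-1}g))\geq1-\epsilon.
\]
Take $k=2h$.
\end{proof}

\medskip

\textbf{Remark.} In Theorem \ref{words} it is not enough to assume that $w$ has finite width. Take $w=[x,y]^2$ and $G=\Alt(5)\wr C_p$. Then $\nu(G)$ is bounded, and $w$ has width at most $2$, with $w(G)=\Alt(5)^p$. Condition on the images of the variables in $C_p$; with probability tending to $1$ they are all non-trivial. Each coordinate of a product of $k$ values is then distributed like a product of $k$ random squares in $\Alt(5)$, which is not uniform. Each coordinate is also independent of all but $O(k)$ of the others. So for fixed $k$, the distance from the uniform measure tends to $1$ as $p\to\infty$. We have not determined exactly which words mix in every PFG group.

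\end{document}
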